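\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{gammaconj}{Gamma conjecture ($K$-theoretic form)}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
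\newcommand{\cZ}{\mathcal Z}
\newcommand{\bt}{\mathbf t}
\newcommand{\ii}{\mathbf i}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\git}{/\!\!/}

\begin{document}

\title{THE GAMMA CONJECTURE FOR MODULI SPACES OF VECTOR BUNDLES ON CURVES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When quantum cohomology is not semisimple, Gamma conjecture II gives way to the prediction that the Stokes decomposition of the Dubrovin connection is defined over the $\hG$-integral structure. We prove this for the moduli space of stable bundles of any rank with fixed determinant of coprime degree on any curve, and for moduli spaces of parabolic bundles with generic weights. The Stokes decomposition comes from a semiorthogonal decomposition of the topological $K$-group whose projectors are induced by Fourier--Mukai functors. We do not lift it to the derived category.

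The proof uses no formula for the quantum product of the moduli space. We first show, by summing the formal decompositions of Iritani and Iritani--Koto, that the conjecture passes in both directions along blow-ups and projective bundles. We then connect the moduli space, through flips of pairs with full flags, to varieties whose Stokes decomposition is trivial.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety. Its genus zero Gromov--Witten invariants define the Dubrovin connection, which gives a linear differential equation in a variable $z$ for each value of a parameter $\bt\in H^{\mathrm{even}}(X)$. At the regular singular point $z=\infty$, the Gamma class labels the solutions by elements of the topological $K$-group $K(X)$ \cite{Iri09,KKP08}. At the irregular point $z=0$, solutions grow like $e^{-u/z}$, where $u$ is an eigenvalue of quantum multiplication by the Euler vector field. A choice of direction splits the solution space into one summand for each $u$. This \emph{Stokes decomposition} is defined by transcendental conditions, and nothing in its definition forces it to respect the lattice $K(X)$.

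For a Fano manifold with semisimple quantum cohomology, Dubrovin's conjecture \cite{Dub98} and its refinement, Gamma conjecture II \cite{GGI16}, predict that the summands are spanned by the members of a full exceptional collection. This has been proved for Grassmannians \cite{GGI16,CDG18}, toric Fano manifolds \cite{FZ19}, quadrics \cite{HK21}, del Pezzo surfaces \cite{HKLSu} and Milnor hypersurfaces \cite{HKLSo}. Without semisimplicity one expects a semiorthogonal decomposition instead \cite{SaSh20,Iri23a}, and Sanda and Shamoto confirmed this for Fano complete intersections of index at least two in projective spaces. These proofs all start from explicit knowledge of the quantum product or of a mirror.

Let $C$ be a curve of genus $g\ge2$ and $\Lambda$ a line bundle of degree prime to $r\geq2$. The moduli space $M_C(r,\Lambda)$ of stable bundles of rank $r$ and determinant $\Lambda$ is a Fano manifold of Picard number one and dimension $(r^2-1)(g-1)$. Its quantum cohomology is not semisimple. For $r=2$, Mu\~noz computed the small quantum ring \cite{Mun99}, and Belmans, Galkin and Mukhopadhyay compared its eigenspaces with a conjectural semiorthogonal decomposition \cite{BGM20}. G\'omez and Lee studied motivic decompositions in higher rank \cite{GL20}. These comparisons do not involve the flat sections. Our main theorem concerns the flat sections, in every rank.

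\begin{thm}[= Theorem \ref{thm-main}]
Let $M$ be $M_C(r,\Lambda)$, or more generally a moduli space of parabolic bundles with fixed determinant and generic weights on a curve of any genus. Then the big quantum cohomology of $M$ converges. At every point of its domain of convergence and for every admissible phase, the Stokes decomposition corresponds, under the $\hG$-integral structure, to a semiorthogonal decomposition of the lattice $K(M)$. The projectors of this decomposition are induced by Fourier--Mukai functors. For $M=M_C(r,\Lambda)$ the domain contains $H^2(M)$, and in particular $\bt=\mathbf0$.
\end{thm}

For parabolic bundles on $\bP^1$ the quantum cohomology is generically semisimple, and we obtain Gamma conjecture II at the level of $K$-theory (Corollary \ref{cor-genus0}). Both results stop short of the categorical conjectures: we construct neither a semiorthogonal decomposition of $\mathcal D^b(M)$ nor, in genus zero, an exceptional collection.

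The proof rests on a criterion, Theorem \ref{thm-criterion}. A blow-up satisfies the conjecture exactly when the original variety and the centre do, and a projective bundle does exactly when its base does. We need both implications, because $M$ is reached by going down as well as up. The input is the formal decomposition of the Dubrovin connection due to Iritani \cite{Iri23b} and Iritani--Koto \cite{IK23}, who predicted that it has an analytic lift compatible with Orlov's decomposition. Results in that direction were obtained for toric blow-ups \cite{Iri20}, split toric bundles \cite{Kot22} and blow-ups of points \cite{MX24}. Shen and Shoemaker \cite{ShSh25} identified the asymptotic classes when only the contracted curves are counted. Our Lemma \ref{lem-asymptotics} is a variant of their computation which keeps the whole asymptotic series; like the argument of Hu and Ke for quadrics, it relies on Meijer's $G$-functions. Convergence is transferred by a Gevrey estimate, Lemma \ref{lem-gevrey}, which is an analytic version of the framing recursion of \cite{HYZZ24} in the spirit of \cite{Iri07}.

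On the geometric side we follow Thaddeus \cite{Tha94} and Bradlow, Daskalopoulos and Wentworth \cite{BDW96} in varying the stability of pairs. In rank at least three the walls involve singular moduli spaces. Adding a full flag, a device found in \cite{BH95,Moc09}, resolves each wall into flips with smooth centres of smaller rank. The induction ends with the symmetric products $\Sym^kC$. For $g\le k\le2g-2$ these are neither minimal nor projective bundles over the Jacobian; Toda related them to $\Sym^{2g-2-k}C$ by d-critical flips \cite{Tod21}. We treat them by a second sequence of smooth flips.

Section \ref{sec-prelim} fixes the notation and formulates the conjecture. Section \ref{sec-criterion} contains all the analysis and ends with the criterion. Section \ref{sec-flips} sets up the flips and deals with symmetric products. The induction on the rank is carried out in Section \ref{sec-proof}.

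\section{Preliminaries}\label{sec-prelim}

In this section and the next, varieties are smooth, projective and connected. The cohomology $H^*(X)$ has complex coefficients and includes the odd part, and $(\cdot,\cdot)$ is the Poincar\'e pairing. The parameter $\bt$ is always even.

\subsection{Quantum cohomology and Dubrovin connection}

Choose a homogeneous basis $T_i$ of $H^{\mathrm{even}}(X)$, integral in degree two. Write $\bt=\sum t^iT_i=\bt^{(2)}+\bt'$, where $\bt^{(2)}$ is the component of degree two. The quantum product is given by
\begin{equation}\label{eq-product}
(\alpha\bullet_\bt\beta,\gamma)=\sum_{d,k}\frac{e^{\bt^{(2)}\cdot d}}{k!}\langle\alpha,\beta,\gamma,\underbrace{\bt',\dots,\bt'}_{k}\rangle_d
=\sum_{d,m}c_{d,m}(\alpha,\beta,\gamma)\,e^{\bt^{(2)}\cdot d}(\bt')^m .
\end{equation}
Here $d$ runs over effective classes modulo torsion and $m$ over multi-indices.

\begin{definition}
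We call $X$ \emph{convergent} if $\|c_{d,m}\|\le K^{1+\omega\cdot d+|m|}$ for some ample class $\omega$ and some constant $K$. The \emph{domain of convergence} $B_X$ is the interior of the set of $\bt$ at which the last series in \eqref{eq-product} converges absolutely.
\end{definition}

Assume that $X$ is convergent. Scaling $\bt'$ to zero retracts $B_X$ onto a nonempty convex subset of $H^2(X)$, so $B_X$ is contractible. Let
\[
E=c_1(X)+\sum_i\big(1-\tfrac12\deg T_i\big)t^iT_i,\qquad \mu=\tfrac12(\deg-\dim X).
\]
By the degree axiom the flow of $E$ preserves $B_X$. Hence $B_X\supset H^2(X)$ if $X$ is Fano. The Dubrovin connection on the trivial $H^*(X)$-bundle over $B_X\times\bC^*$ is
\[
\nabla_{\partial_{t^i}}=\partial_{t^i}+z^{-1}(T_i\bullet_\bt),\qquad
\nabla_{z\partial_z}=z\partial_z-z^{-1}(E\bullet_\bt)+\mu .
\]
We write $B_X^\circ$ for the subset of $B_X$ where $(E\bullet_\bt)$ has the largest number of distinct eigenvalues. It is open, dense and connected.

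\subsection{Flat sections around \texorpdfstring{$z=\infty$}{z=infinity}}

Let $K(X)$ be the topological $K$-group $K^0(X)\oplus K^1(X)$ modulo torsion. The Euler form $\chi(V,V')=\int_X\ch(V^\vee)\ch(V')\operatorname{td}(X)$ is unimodular on it. Put $\Ch=(2\pi\ii)^{\deg/2}\ch$, and let $\hG_X$ be the multiplicative class of $T_X$ attached to $\Gamma(1+x)$. With $\cL(\bt,z)$ the standard fundamental solution built from descendant invariants, set
\[
\cZ(V)=(2\pi)^{-\dim X/2}\,\cL(\bt,z)\,z^{-\mu}z^{c_1(X)}\,\hG_X\Ch(V).
\]
This identifies $K(X)_\bC$ with the space of multivalued flat sections. Moreover
\begin{equation}\label{eq-pairing}
\big(\cL(\bt,-z)\alpha,\cL(\bt,z)\beta\big)=(\alpha,\beta),\qquad
\big(\cZ(V)(\bt,e^{-\pi\ii}z),\cZ(V')(\bt,z)\big)=\chi(V,V');
\end{equation}
see \cite{Iri09,GGI16}. On $K^1$ the second identity holds up to a nonzero constant. This will not matter, because all our subspaces are graded by parity.

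Fourier--Mukai functors act on topological $K$-groups, and adjoint functors induce maps that are adjoint for $\chi$. The endomorphisms of $K(X)$ induced by such functors therefore form a ring closed under left and right adjoints. For a subgroup $A$, put $A^\perp=\{V:\chi(A,V)=0\}$ and ${}^\perp A=\{V:\chi(V,A)=0\}$.

\begin{definition}
A subgroup $A\subset K(X)$ is \emph{admissible} if $K(X)=A\oplus A^\perp$ and the resulting projection $e_A$ onto $A$ is induced by a Fourier--Mukai functor. A subspace of $K(X)_\bC$ is admissible if it is spanned by an admissible subgroup.
\end{definition}

\begin{lemma}\label{lem-admissible}
\begin{enumerate}
\item[(1)] If $A$ is admissible, then $K(X)=A\oplus{}^\perp A$, and $A^\perp$ and ${}^\perp A$ are admissible.
\item[(2)] Let $A=A_1\oplus A_2$ with $\chi(A_2,A_1)=0$. If two of $A,A_1,A_2$ are admissible, so is the third.
\item[(3)] For a fully faithful Fourier--Mukai functor $\Phi$, a subgroup $A$ is admissible if and only if $\Phi(A)$ is.
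\end{enumerate}
\end{lemma}
\begin{proof}
The left adjoint $e'_A$ of $e_A$ is the projection onto $A$ along ${}^\perp A$, so admissibility can be tested with either projection. We have $e_{{}^\perp A}=1-e'_A$ and $e'_{A^\perp}=1-e_A$, which gives (1). For (2) use
\[
e_A=e_{A_2}+e_{A_1}(1-e_{A_2}),\qquad e_{A_2}=(1-e'_{A_1})e_A,\qquad e'_{A_1}=(1-e_{A_2})e'_A .
\]
For (3) use $e_{\Phi(A)}=\Phi e_A\Phi^R$ and $e_A=\Phi^Re_{\Phi(A)}\Phi$, where $\Phi^R$ is the right adjoint.
\end{proof}

\subsection{Flat sections around \texorpdfstring{$z=0$}{z=0}}

For $\bt\in B_X$ and $\theta,c\in\bR$, define the \emph{growth filtration}
\[
F_c(\bt,\theta)=\Big\{V\in K(X)_\bC:\ \limsup_{z\to0,\ \arg z=\theta}|z|\log\|\cZ(V)(\bt,z)\|\le c\Big\}.
\]
We call the subspaces $F_c(\bt,\theta)$ its \emph{steps}. A phase $\phi$ is \emph{admissible} at $\bt$ if $e^{\ii\phi}$ is parallel to no nonzero difference of eigenvalues of $(E\bullet_\bt)$. The next statement is a form of the classical sectorial decomposition. We include a proof in Section \ref{sec-gevrey}.

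\begin{prop}\label{prop-stokes}
Let $u_1,\dots,u_m$ be the distinct eigenvalues of $(E\bullet_{\bt_0})$, and let $\phi$ be admissible at $\bt_0$. There is a decomposition $K(X)_\bC=\cV_1\oplus\dots\oplus\cV_m$ into nonzero subspaces with the following property. If $|\theta_0-\phi|\le\frac\pi2$ and $c$ differs from all the numbers $c_a=-\Re(u_ae^{-\ii\theta_0})$, then
\begin{equation}\label{eq-steps}
F_c(\bt,\theta)=\bigoplus_{c_a<c}\cV_a\qquad\text{for all $(\bt,\theta)$ near $(\bt_0,\theta_0)$.}
\end{equation}
\end{prop}

This is the \emph{Stokes decomposition} at $(\bt_0,\phi)$. Number the eigenvalues so that $\Im(e^{-\ii\phi}u_a)$ decreases. The steps at $\theta=\phi+\frac\pi2$ are then the sums $\cV_1+\dots+\cV_a$, and those at $\theta=\phi-\frac\pi2$ are the sums $\cV_a+\dots+\cV_m$. So the decomposition is unique. For $V\in\cV_b$ and $V'\in\cV_a$ with $b>a$, the second pairing in \eqref{eq-pairing} tends to zero along $\arg z=\phi+\frac\pi2$. Hence
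\begin{equation}\label{eq-semiorth}
\chi(\cV_b,\cV_a)=0\qquad(b>a).
\end{equation}

\subsection{Statement of the Gamma conjecture}

We use the following form of the predictions in \cite{KKP08,SaSh20,Iri23a}.

\begin{gammaconj}
The variety $X$ is convergent. For every $\bt\in B_X$ and every phase admissible at $\bt$, the subgroups $K(X)\cap\cV_a$ are admissible and
\[
K(X)=\bigoplus_a\big(K(X)\cap\cV_a\big).
\]
\end{gammaconj}

From now on ``the Gamma conjecture'' means this statement. By \eqref{eq-semiorth} and Lemma \ref{lem-admissible}, the decomposition is then semiorthogonal and its projectors are induced by Fourier--Mukai functors. For a disconnected variety we apply the conjecture to each component.

\section{A sufficient condition for the Gamma conjecture}\label{sec-criterion}

The goal of this section is Theorem \ref{thm-criterion}, on blow-ups and projective bundles.

\subsection{Summation of formal gauge transformations}\label{sec-gevrey}

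Let $b=(x,t^1,\dots,t^s)$ be formal coordinates. By a \emph{framed connection} we mean a flat connection on a trivial bundle, of the form
\[
\nabla=d+z^{-1}A(b)+\big(\mu-z^{-1}U(b)\big)\frac{dz}z .
\]
Here $\mu$ is a constant matrix and $U$ is a matrix over $\bC[[b]]$. The matrix $A$ consists of formal one-forms with a logarithmic pole along $x=0$, and its residue at $b=0$ is nilpotent. The connection is \emph{convergent} if $A$ and $U$ are. A series $P=\sum_kP^{(k)}(b)z^k$ is \emph{Gevrey} if its Borel transform $\widehat P=\sum_kP^{(k)}(b)\zeta^k/k!$ converges near $(b,\zeta)=(0,0)$.

\begin{lemma}\label{lem-gevrey}
Let $\nabla,\nabla'$ be framed connections and $P$ an invertible matrix over $\bC[[b,z]]$ with $\nabla'P=P\nabla$. Suppose that $\nabla$ is convergent and $P_0=P|_{b=0}$ is Gevrey.
\begin{enumerate}
\item[(1)] The connection $\nabla'$ is convergent and $P$ is Gevrey.
\item[(2)] Suppose that $e^{\ii\phi}$ is parallel to no nonzero difference of eigenvalues of $U(0)$. Then for some $\eta>0$ the series $P$ has a Borel sum $\widetilde P$, holomorphic for small $b$ and $|\arg z-\phi|<\frac\pi2+\eta$. It satisfies $\nabla'\widetilde P=\widetilde P\nabla$ and is asymptotic to $P$ as $z\to0$, uniformly in $b$.
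\end{enumerate}
\end{lemma}
\begin{proof}
(1) Contract $A$ and $A'$ with $x\partial_x+\sum t^i\partial_{t^i}$, and let $A_n,A'_n$ be the parts of degree $n$ in $b$ of the results. Write $P=(1+R_1+R_2+\cdots)P_0$ with $R_n$ of degree $n$ in $b$, and put $\bar A_n=P_0A_nP_0^{-1}$. The equation $\nabla'P=P\nabla$ gives $\bar A_0=A'_0$ and, for $n\ge1$,
\[
(nz+\ad A'_0)R_n+A'_n=C_n,\qquad C_n:=\bar A_n+\sum_{0<m<n}\big(R_m\bar A_{n-m}-A'_{n-m}R_m\big).
\]
Choose $J\geq1$ with $(\ad A_0')^J=0$, and let $Sf=(f-f|_{z=0})/z$. Since $A'_n$ does not depend on $z$,
\begin{equation}\label{eq-recursion}
R_n=\sum_{j=1}^Jn^{-j}(-\ad A'_0)^{j-1}S^jC_n,\qquad A'_n=\big(C_n-[A'_0,R_n]\big)\big|_{z=0}.
\end{equation}

For a matrix of polynomials in $b$, let $|\cdot|$ be the supremum of its operator norm on the unit polydisc. For $f=\sum f_kz^k$ and an integer $p\ge0$, put
\[
\|f\|_p=\sum_k|f_k|\,\rho^k\frac{p!}{(p+k)!}.
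\]
These norms are submultiplicative and decrease with $p$, and
\[
\|Sf\|_{p+1}\le(p+1)\rho^{-1}\|f\|_p .
\]
Fix $\rho>0$ so small that $\|P_0^{\pm1}\|_0<\infty$. Then $\|\bar A_n\|_0\le K^n$ for $n\ge1$ and some $K$.

Let $y_n=\|R_n\|_{Jn}+|A'_n|$. In \eqref{eq-recursion} each application of $S$ costs a factor at most $Jn/\rho$, and comes with a factor $n^{-1}$. So there is $K'$, independent of $n$, with
\[
y_n\le K'\|C_n\|_{J(n-1)}\le K'\Big(K^n+\sum_{0<m<n}y_m(K^{n-m}+y_{n-m})\Big).
\]
Thus $\sum y_nv^n$ is majorized by the solution $Y(v)$ of $Y=K'(a+aY+Y^2)$ with $Y(0)=0$, where $a=\sum_{n\ge1}K^nv^n$. This solution is analytic, so $y_n\le K_1^n$ for some $K_1$. The coefficient of $z^k$ in $R_n$ therefore has norm at most $K_1^n2^{Jn+k}\rho^{-k}k!$, and $P$ is Gevrey. Finally $A',U'$ are the conjugates of $A,U$ by $P^{(0)}$, so they converge.

(2) The $z$-component of $\nabla'P=P\nabla$ becomes
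\[
(\mathcal U-\zeta)\,\partial_\zeta\widehat P=\mu'\widehat P-\widehat P\mu,\qquad \mathcal U(Y):=U'Y-YU .
\]
By (1), $\widehat P$ is holomorphic on a disc $|\zeta|<\rho'$ independent of $b$. For small $b$, each eigenvalue of $\mathcal U$ lies either in $|\zeta|<\rho'/2$ or outside a fixed thin sector around $\arg\zeta=\phi$. So $\widehat P$ continues to that sector. It has polynomial growth there, uniformly in $b$, because the system is Fuchsian at infinity. Take $\widetilde P=z^{-1}\int_0^\infty\widehat Pe^{-\zeta/z}d\zeta$ along rays in the sector. Borel summation commutes with products and derivatives, so the claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-stokes}]
Over $\bC[[\bt-\bt_0,z]]$ the Dubrovin connection splits uniquely into blocks indexed by the $u_a$; see \cite{HYZZ24}. Let $\Pi_a$ be the corresponding flat projectors. They are Gevrey at $\bt_0$ by the classical splitting lemma \cite{Bal00}. Apply Lemma \ref{lem-gevrey}, without the variable $x$, to $P=1+\Pi_a$. We obtain flat projectors $\widetilde\Pi_a$ on a sector $|\arg z-\phi|<\frac\pi2+\eta$, which define the subspaces $\cV_a$.

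As $(\bt,z)\to(\bt_0,0)$, the projector $\widetilde\Pi_a$ tends to the spectral projector of $u_a$. So $y=\cZ(V)$ with $0\neq V\in\cV_a$ satisfies $z^2\partial_zy=(u_a+n_a+o(1))y$, with $n_a$ nilpotent. Choose a norm in which $n_a$ is small. Gronwall's inequality shows that the upper and lower limits of $|z|\log\|y\|$ along $\arg z=\theta$ are as close to $c_a$ as we please, once $(\bt,\theta)$ is close to $(\bt_0,\theta_0)$. Since the $\widetilde\Pi_a$ are bounded, \eqref{eq-steps} follows.
\end{proof}

\subsection{Reduction to one parameter and one direction}

Say that $\theta$ is \emph{generic} at $\bt$ if $\theta-\frac\pi2$ is admissible at $\bt$.

\begin{prop}\label{prop-onepoint}
Let $X$ be convergent, let $\bt_1\in B_X^\circ$, and let $\theta_1$ be generic at $\bt_1$. Then $X$ satisfies the Gamma conjecture if and only if all steps of $F(\bt_1,\theta_1)$ are admissible.
\end{prop}
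\begin{proof}
The forward implication follows from \eqref{eq-steps}, \eqref{eq-semiorth} and Lemma \ref{lem-admissible}(2).

For the converse, first let $\bt\in B_X$ be arbitrary. Suppose that $\theta$ is generic at $\bt$ and that the steps $0=F^0\subset F^1\subset\dots\subset F^m$ of $F(\bt,\theta)$ are admissible. By \eqref{eq-semiorth}, the Stokes summands for the phase $\theta-\frac\pi2$ are the spaces $F^a\cap{}^\perp F^{a-1}$. Those for the phase $\theta+\frac\pi2$ are the spaces $F^a\cap(F^{a-1})^\perp$. By Lemma \ref{lem-admissible}, the assertion of the conjecture holds for these two phases. By \eqref{eq-steps}, the steps of $F(\bt,\theta')$ are then admissible for $|\theta'-\theta|\le\pi$. Repeating the argument, we get the assertion at $\bt$ for all phases, and admissibility of the steps in all directions.

Now fix $\bt_0\in B_X$ and $\theta$ generic at $\bt_0$. By \eqref{eq-steps}, every step of $F(\bt_0,\theta)$ is a step of $F(\bt,\theta)$ for $\bt$ near $\bt_0$. If $\bt_0\in B_X^\circ$, the two filtrations have equally many steps, hence the same steps. So the set of points of $B^\circ_X$ at which the assertion holds is open and closed. It contains $\bt_1$, so it is all of $B_X^\circ$. The case $\bt_0\notin B_X^\circ$ follows because $B_X^\circ$ is dense.
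\end{proof}

\subsection{The formal decomposition}\label{sec-formal}

Let $N$ be a vector bundle of rank $r\ge2$ on $Z$, with Chern roots $\delta_i$, and put $e_\lambda(N)=\prod_i(\lambda+\delta_i)$. Let $\pi:\bP(N)\to Z$ be the bundle of lines, and let $p=c_1(\cO(1))$. We treat two cases together, distinguished by $\epsilon\in\{0,1\}$.
\begin{itemize}
\item For $\epsilon=0$, let $Y=\bP(N)$. We twist $N$ so that $N^\vee$ is globally generated, and fix an ample integral class $\omega$ on $Z$.
\item For $\epsilon=1$, let $\varphi:Y\to X$ be the blow-up along $\imath:Z\hookrightarrow X$, with normal bundle $N$ and exceptional divisor $\jmath:\bP(N)\hookrightarrow Y$. We fix an ample integral class $\omega$ on $X$.
\end{itemize}
Pull-backs of $\omega$ are also written $\omega$. Put $\nu=r-\epsilon$. Let $Z_0,\dots,Z_{\nu-1}$ be copies of $Z$, and if $\epsilon=1$ let $Z_\nu=X$.

For $\epsilon=0$ and $f\in H^*(Z)[[\lambda]]$, put $\kappa(f)=f(p)$. For $\epsilon=1$, the series $f$ is understood to come with a class $\alpha\in H^*(X)$ such that $\imath^*\alpha=f(0)$, and we put
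\[
\kappa(f)=\kappa(\alpha,f)=\varphi^*\alpha-\jmath_*\frac{f(p)-f(0)}p .
\]
In both cases $\kappa$ is a ring homomorphism, and every class on $Y$ is $\kappa(f)$ for a polynomial $f$ of degree less than $r$.

Let $\Delta(y)$ be Stirling's asymptotic series for $(2\pi z)^{-1/2}z^{y/z}\Gamma(y/z)$:
\[
\Delta(y)=y^{-1/2}\exp\Big(\frac{y\log y-y}z+\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\Big(\frac zy\Big)^{2k-1}\Big).
\]
For $l\in\bZ$, define $\lambda_l$ by $\log\lambda_l=-(2l+\epsilon)\pi\ii/\nu$. Let $\cA_l(f)$ be the formal saddle point expansion at $\lambda_l$, with this branch of the logarithm, of
\begin{equation}\label{eq-saddle}
z^{-1/2}\int f(\lambda)\,e^{(2l+\epsilon)\pi\ii\lambda/z}\,\big(\lambda\Delta(\lambda)\big)^{-\epsilon}\prod_i\Delta(\lambda+\delta_i)\,d\lambda .
\end{equation}
It lies in $e^{-\nu\lambda_l/z}H^*(Z)((z))$. Changing the branch gives
\begin{equation}\label{eq-branch}
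\cA_{l+\nu}(f)=\pm e^{-2\pi\ii c_1(N)/z}\cA_l(f).
\end{equation}

\begin{thm}[Iritani, Iritani--Koto]\label{thm-formal}
There are formal series $\varsigma_j\in H^{\mathrm{even}}(Z_j)[[x,\bt]]$, where $\bt\in H^{\mathrm{even}}(Y)$, and an isomorphism $\Psi=(\Psi_j):H^*(Y)\to\bigoplus_jH^*(Z_j)$ over $\bC[[x,\bt,z]]$, with the following properties. A superscript $\circ$ denotes the value at $x=0$, $\bt=\mathbf 0$.
\begin{enumerate}
\item[(1)] The map $\Psi$ intertwines the Dubrovin connection of $Y$ at $\bt+\omega\log x$ with the direct sum of those of the $Z_j$ at $\varsigma_j+\omega\log x$. The Jacobian of $(\varsigma_j)_j$ with respect to $\bt$ is invertible at the origin.
\item[(2)] There are integers $l_0,\dots,l_{\nu-1}$, distinct modulo $\nu$, such that the $H^0$-component of $\varsigma_j^\circ$ is $u_j=\nu\lambda_{l_j}$. For $\epsilon=1$, that of $\varsigma_\nu^\circ$ is $u_\nu=0$.
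\item[(3)] There are constants $a_j\ne0$ such that, for $f$ of degree less than $r$,
\begin{align*}
e^{-\varsigma_j^\circ/z}\,\Psi_j^\circ(-z)\kappa(f)&=a_j\,\cA_{l_j}(f)&&(j<\nu),\\
e^{-\varsigma_\nu^\circ/z}\,\Psi_\nu^\circ(-z)\kappa(f)&=\alpha+\sum_{k\ge1}\frac{\imath_*\big(f(kz)\prod_{c=1}^{k-1}e_{cz}(N)\big)}{k!\,(-z)^k}&&(\epsilon=1).
\end{align*}
\item[(4)] Let $\cL^\circ$ be the fundamental solution of $Y$ at $\bt=\mathbf0$ in which only the classes with $\omega\cdot d=0$ are counted. For $f$ of degree less than $r$,
\[
\cL^\circ(z)^{-1}\kappa(f)=\kappa(f)+\sum_{k\ge1}\kappa\bigg(f(\lambda+kz)\frac{\prod_{c=0}^{k-1}(-\lambda-cz)^\epsilon}{\prod_{c=1}^ke_{\lambda+cz}(N)}\bigg).
\]
For $\epsilon=1$ the terms with $k\ge1$ have $\alpha=0$.
\end{enumerate}
\end{thm}

For $\epsilon=0$ this is \cite[Theorems 1.1 and 1.7]{IK23}, with the initial conditions given in Section 5 there. For $\epsilon=1$ it is \cite[Theorem 5.18, Section 5.8 and Corollary 4.11]{Iri23b}; the initial conditions are also collected in \cite{Iri26}. We have set the Novikov variable of a contracted line equal to $1$, which is possible by homogeneity. We have also put $Q^d=x^{\omega\cdot d}$ and set the odd parameters to zero. Our $\lambda$ is the negative of the one in \cite{Iri23b}. The integrand there has a factor $\Delta(-\lambda)$, which is a constant multiple of $e^{(2l+1)\pi\ii\lambda/z}/(\lambda\Delta(\lambda))$.

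Both connections in (1) are framed, with residue $\omega\cup$ at the origin. Define $P:\bigoplus_jH^*(Z_j)\to H^*(Y)$ by
\[
(\gamma,P(z)\gamma')=(\Psi(-z)\gamma,\gamma').
\]
The pairings are flat, so $P$ is also an invertible map intertwining the connections. Let $\cZ^\circ$ and $\cZ_j^\circ$ be the maps $\cZ$ for $Y$ and $Z_j$, with $\cL$ replaced by $\cL^\circ$ and $e^{-\varsigma^\circ_j/z}$ respectively. They give the flat sections over the origin. Note that
\begin{equation}\label{eq-moderate}
e^{u_j/z}\cZ_j^\circ(V)\ \text{ is a polynomial in $z^{\pm1/2}$ and $\log z$.}
\end{equation}
In particular, the differential system satisfied by $P^\circ$ has only the slopes $0$ and $1$ at $z=0$. Formal power series solutions of such a system are Gevrey \cite{Ram84}. So $P^\circ$ and its inverse are Gevrey.

\begin{prop}\label{prop-convergence}
The variety $Y$ is convergent if and only if all the $Z_j$ are.
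\end{prop}
\begin{proof}
We first check that $Y$ is convergent exactly when its structure constants at $\bt+\omega\log x$ converge near $(x,\bt)=(0,\mathbf0)$. The class $a\omega+c_1(Y)$ is ample for large $a$. So by the degree axiom, $c_{d,m}\ne0$ implies $\|d\|=O(1+\omega\cdot d+|m|)$. The coefficient of $x^n(\bt')^m$ is therefore a Laurent polynomial of degree $O(1+n+|m|)$ in the exponentials of the coordinates of $\bt^{(2)}$. For a polynomial of degree $D$, the largest coefficient and the supremum on a fixed polydisc bound each other up to a factor exponential in $D$. This proves the claim. Since $\omega$ is ample on $Z_j$, the whole coefficient of $x^n$ for $Z_j$ is a polynomial of degree $O(1+n)$ in $\bt'$ and in these exponentials and their inverses. So $Z_j$ is convergent exactly when its structure constants converge near $(0,\varsigma_j^\circ)$.

Suppose that $Y$ is convergent. By Lemma \ref{lem-gevrey}, the pulled-back connection of each $Z_j$ converges. Applying its matrix $A$ to the unit gives $d\varsigma_j+\omega\,dx/x$, so the $\varsigma_j$ converge. The change of variables is then an analytic isomorphism, and the $Z_j$ are convergent. For the converse, use $x$ and the $\varsigma_j-\varsigma_j^\circ$ as coordinates and exchange the two sides.
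\end{proof}

\subsection{Explicit computations}

Define $\Phi_l:K(Z)\to K(Y)$ by $\Phi_l(V)=\pi^*V\otimes\cO(l)$ for $\epsilon=0$, and by $\Phi_l(V)=\jmath_*(\pi^*V\otimes\cO(l))$ for $\epsilon=1$.

Fix a small $\theta\ne0$ such that $e^{\ii\theta}$ is neither parallel nor perpendicular to any $u_i-u_j$ with $i\neq j$. Exactly $\nu$ consecutive integers $l$ satisfy
\begin{equation}\label{eq-window}
|\theta-\Im\log\lambda_l|<\pi ,
\end{equation}
and they lie between $-\nu$ and $\nu-1$. By Orlov's theorem \cite{Orl92}, the corresponding functors $\Phi_l$ are fully faithful and give a semiorthogonal decomposition of $\mathcal D^b(Y)$, provided that for $\epsilon=1$ we insert $\varphi^*$ between the negative and the nonnegative $l$. So $K(Y)$ is the semiorthogonal direct sum of their images.

\begin{lemma}\label{lem-asymptotics}
For $j<\nu$, let $l\equiv l_j\pmod\nu$ satisfy \eqref{eq-window}, and let $\Theta_j:K(Z_j)\to K(Y)$ be $\Phi_l$ composed with the twist by a suitable power of $\det N$. For $\epsilon=1$ let $\Theta_\nu=\varphi^*$. Then there are constants $b_j\ne0$ such that, for all $V\in K(Z_j)$,
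\[
e^{u_j/z}\cZ^\circ(\Theta_jV)\ \sim\ b_j\,e^{u_j/z}P^\circ\cZ_j^\circ(V)
\]
to all orders in $z$, as $z\to0$ with $\arg z=\theta$.
\end{lemma}
\begin{proof}
We pair both sides with $\kappa(f)$, where $f$ has degree less than $r$. Terms multiplied by $\epsilon$ below are absent when $\epsilon=0$. The usual push-forward formula for $\pi$ gives
\[
\int_Y\kappa(h)=\epsilon\int_X\alpha+\int_Z\Res_{s=0}\frac{h(s)}{(-s)^\epsilon\,e_s(N)}
\]
for any $h$, where $\alpha$ is the class attached to $h$ and we expand in the nilpotent $\delta_i$. By the Euler sequence, and by \cite[Section 15.4]{Ful98} for the blow-up,
\[
c_1(Y)=\kappa\big(c_1(Z)+c_1(N)+\nu\lambda\big),\qquad
\hG_Y=\kappa\Big(\hG_Z\,\Gamma(1-\lambda)^\epsilon\prod_i\Gamma(1+\lambda+\delta_i)\Big).
\]
For $\epsilon=1$ the attached classes on $X$ are $c_1(X)$ and $\hG_X$.

Suppose that $G\in K(Y)$ has $\Ch(G)=\kappa(g)$, with $g(\lambda)$ a Laurent polynomial in $e^{2\pi\ii\lambda}$ and with attached class $\beta$. Let a prime denote the action of $z^{\deg/2}$ on $H^*(X)$ or $H^*(Z)$. Use the first identity of \eqref{eq-pairing}, insert Theorem \ref{thm-formal}(4), and shift $s$ by $k$ in the $k$-th term. The functional equation of $\Gamma$ gives
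\begin{multline}\label{eq-residues}
(2\pi z)^{\dim Y/2}\big(\kappa(f),\cZ^\circ(G)\big)=\epsilon\int_X\alpha'\,z^{c_1(X)}\hG_X\,\beta\\
+\int_Z\sum_{k\ge0}\Res_{s=-k}f'(zs)\,z^{c_1(Z)}\hG_Z\,g(s)\,z^{\nu s+c_1(N)}\,\Gamma(-s)^\epsilon\prod_i\Gamma(s+\delta_i).
\end{multline}

First take $G=\Phi_l(V)$. Then $\beta=0$ and $g(s)=\Ch(V)e^{2\pi\ii ls}(1-e^{2\pi\ii s})^\epsilon$. Since $\Gamma(-s)(1-e^{2\pi\ii s})=2\pi\ii\,e^{\pi\ii s}/\Gamma(1+s)$, we have to expand
\[
\sum_{k\ge0}\Res_{s=-k}f'(zs)\,w^{-s}\,\frac{\prod_i\Gamma(s+\delta_i)}{\Gamma(1+s)^\epsilon},\qquad w=(\lambda_l/z)^\nu .
\]
For $f=1$ this is Meijer's function $G^{r,0}_{\epsilon,r}(w)$ with lower parameters $\delta_i$, and powers of $s$ are produced by applying $-w\partial_w$. By \cite[Section 5.7, Theorem 5]{Luk69}, this function has a single asymptotic expansion with exponential factor $\exp(-\nu w^{1/\nu})$, valid for $|\arg w|<(\nu+\frac12)\pi$. The expansion is locally uniform in the parameters, so it can be differentiated in them as well as in $w$. On $\arg w=0$ it is computed by the saddle point method at $s=w^{1/\nu}$, using Stirling's series. By \eqref{eq-window}, our ray lies in the sector of validity.

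Substitute $\lambda=zs$ and use $\dim Y=\dim Z+r-1+\epsilon$. Comparing with \eqref{eq-saddle}, we find
\[
\big(\kappa(f),\cZ^\circ(\Phi_lV)\big)\ \sim\ \mathrm{const}\cdot\big(\cA_l(f),\,z^{-\mu}z^{c_1(Z)}\hG_Z\Ch(V)\big),
\]
with a nonzero constant. By \eqref{eq-branch}, replacing $l$ by $l_j$ on the right amounts, up to sign, to twisting $V$ by a power of $\det N$. Theorem \ref{thm-formal}(3) and the definition of $P$ now give the claim for $j<\nu$.

Next take $\epsilon=1$ and $G=\varphi^*V$, so that $\beta=\Ch(V)$ and $g=\imath^*\Ch(V)$. For $\nu|\arg z|<(r+1)\pi/2$, the sum in \eqref{eq-residues} equals $\frac1{2\pi\ii}$ times the integral over $\Re s=\frac12$. Moving the line to the right gives its asymptotic expansion, with one term for each pole $s=k\ge1$ of $\Gamma(-s)$. Since $\prod_i\Gamma(k+\delta_i)=\hG(N)\prod_{c=1}^{k-1}e_c(N)$, the contribution of that pole is
\[
\int_X\bigg(\frac{\imath_*\big(f(kz)\prod_{c=1}^{k-1}e_{cz}(N)\big)}{k!\,(-z)^k}\bigg)'z^{c_1(X)}\hG_X\Ch(V).
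\]
This agrees with the second formula of Theorem \ref{thm-formal}(3).
\end{proof}

\subsection{A criterion for the Gamma conjecture}

\begin{thm}\label{thm-criterion}
\begin{enumerate}
\item[(1)] A projective bundle $\bP(N)\to Z$ satisfies the Gamma conjecture if and only if $Z$ does.
\item[(2)] The blow-up of $X$ along a smooth subvariety $Z$ of codimension at least two satisfies the Gamma conjecture if and only if both $X$ and $Z$ do.
\end{enumerate}
\end{thm}
\begin{proof}
We keep the notation above. By Proposition \ref{prop-convergence}, we may assume that $Y$ and all the $Z_j$ are convergent. Let $\widetilde P$ be the Borel sum of $P$ in the direction $\theta$. It is invertible and takes flat sections to flat sections. Write $\cZ'$ for the direct sum of the maps $\cZ$ of the $Z_j$. Then there is a constant isomorphism $\Theta:\bigoplus_jK(Z_j)_\bC\to K(Y)_\bC$ with
\begin{equation}\label{eq-Theta}
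\widetilde P\,\cZ'(V)=\cZ(\Theta V)
\end{equation}
for small $x>0$ and small $\bt$.

\emph{Step 1: the limit $x\to0$.} By the divisor axiom, the two fundamental solutions have the forms $\bar\cL x^{-\omega/z}$ and $\bar\cL'x^{-\omega/z}$, where $\bar\cL,\bar\cL'$ are power series in $x$. These converge, since the singularity along $x=0$ is logarithmic. Equation \eqref{eq-Theta} reads
\[
\bar\cL^{-1}\widetilde P\bar\cL'=x^{-\omega/z}\,D(z)\,x^{\omega/z},
\]
where $D(z)$ does not depend on $x$ or $\bt$. The left side has a limit as $x\to0$ and the right side is a polynomial in $\log x$. So both sides equal $D(z)$, and \eqref{eq-Theta} also holds over the origin, for $\cZ^\circ$ and the $\cZ_j^\circ$.

\emph{Step 2: triangularity.} The numbers $c_j=-\Re(u_je^{-\ii\theta})$ are distinct. Let $V\in K(Z_j)$. By Step 1 and Lemma \ref{lem-asymptotics}, the flat section over the origin attached to $\Theta^{-1}\Theta_jV-b_jV$ is $O(|z|^ne^{c_j/|z|})$ on the ray, for every $n$. By \eqref{eq-moderate}, its components with $c_i\ge c_j$ vanish. Thus
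\begin{equation}\label{eq-triangular}
\Theta^{-1}\Theta_jV\in b_jV+\bigoplus_{c_i<c_j}K(Z_i)_\bC .
\end{equation}

\emph{Step 3: comparison of the filtrations.} Each $\varsigma_j$ is a submersion in $\bt$. So we can choose $(x,\bt)$ close to the origin, with $x>0$, such that the corresponding parameters lie in $B_Y^\circ$ and in all the $B^\circ_{Z_j}$. Choose $\theta'$ close to $\theta$ and generic at all these parameters. Let $F^Y$ and $F^{Z_j}$ be the growth filtrations there.

Since $\widetilde P^{\pm1}$ are bounded as $z\to0$, we have $F_c^Y=\Theta\big(\bigoplus_jF_c^{Z_j}\big)$. The eigenvalues for $Z_j$ are close to $u_j$, so all jumps of $F^{Z_j}$ are close to $c_j$. By \eqref{eq-triangular}, for $c$ close to $c_j$,
\begin{equation}\label{eq-comparison}
F^Y_c=\Theta_j\big(F_c^{Z_j}\big)\oplus\bigoplus_{c_i<c_j}\Theta_iK(Z_i)_\bC .
\end{equation}
Recall that $K(Y)$ is the semiorthogonal direct sum of the admissible subgroups $\Theta_iK(Z_i)$. By Lemma \ref{lem-admissible}(2) and (3), $F^Y_c$ is therefore admissible if and only if $F_c^{Z_j}$ is. Proposition \ref{prop-onepoint} completes the proof.
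\end{proof}

\section{Flips and symmetric products of curves}\label{sec-flips}

We now introduce a class $\cC$ of varieties to which the criterion applies. The main result of this section is Proposition \ref{prop-sym}, which places the symmetric products of a general curve in $\cC$.

\subsection{Basic varieties}

\begin{definition}
A smooth projective variety is \emph{basic} if its canonical class is nonnegative on rational curves and, for all classes $\gamma_1,\dots,\gamma_k$, the invariants $\langle\gamma_1,\dots,\gamma_k\rangle_d$ grow at most exponentially with the degree of $d$.
\end{definition}

\begin{lemma}\label{lem-basic}
\begin{enumerate}
\item[(1)] A basic variety satisfies the Gamma conjecture.
\item[(2)] A product of basic varieties is basic.
\item[(3)] If $K_X$ is relatively ample for a morphism from $X$ to an abelian variety, then $X$ is basic.
\item[(4)] For a curve $C$ of genus $g$ and $0\le k\le g-1$, the variety $\Sym^kC$ is basic.
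\end{enumerate}
\end{lemma}
\begin{proof}
(1) Only classes with $c_1(X)\cdot d\le0$ contribute. By the degree axiom, $c_{d,m}=0$ for $|m|>\dim X$, so $X$ is convergent. The same axiom shows that quantum multiplication by a class of positive degree raises degrees. Hence $(E\bullet_\bt)$ has a single eigenvalue, and the Stokes decomposition is trivial.

(2) The homology of $\overline M_{0,k}$ is spanned by boundary strata. By the splitting axiom, the Gromov--Witten classes in $H^*(\overline M_{0,k})$ of a basic variety therefore also grow at most exponentially. Now apply the product formula \cite{Beh99}.

(3) Rational curves lie in the fibres. The insertions determine $K_X\cdot d$, so only finitely many $d$ contribute.

(4) Let $h$ be the ample class of the divisor $\Sym^{k-1}C$. The canonical class is $(g-1-k)h$ plus a class pulled back from $J=\Pic^kC$. For $k<g-1$ we apply (3).

Let $k=g-1$. Rational curves lie in linear systems, so there is one Novikov variable $x$. The three-point series were computed by Bertram and Thaddeus \cite{BT01} and converge near $x=0$. For more insertions we use the reconstruction argument of \cite{KM94}. The correlators are multilinear over $H^*(J)$, and $h$ generates the cohomology over $H^*(J)$. Let $\circ$ be the small quantum product. By the WDVV equations and the divisor axiom,
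\[
\langle h\circ\alpha,\beta,\gamma_3,\dots,\gamma_n\rangle-\langle\alpha,h\circ\beta,\gamma_3,\dots,\gamma_n\rangle
\]
is a polynomial in series with fewer than $n$ insertions and their derivatives. The quantum powers of $h$ generate the cohomology over $H^*(J)\otimes\bC\{x\}$. So for $n\ge4$ we can move all factors off the first insertion, and the correlator that remains vanishes. Convergence follows by induction on $n$.
\end{proof}

\begin{definition}
Let $\cC$ be the smallest class of smooth projective varieties, possibly disconnected or empty, that contains the basic varieties and obeys the following rules.
\begin{enumerate}
\item[(a)] A variety lies in $\cC$ if and only if all its components do.
\item[(b)] For a vector bundle $N$ of positive rank on $Z$, we have $\bP(N)\in\cC$ if and only if $Z\in\cC$.
\item[(c)] If $Z\subset X$ and $Z\in\cC$, then $X\in\cC$ if and only if the blow-up of $X$ along $Z$ lies in $\cC$.
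\end{enumerate}
\end{definition}

By Theorem \ref{thm-criterion} and Lemma \ref{lem-basic}(1), \emph{every variety in $\cC$ satisfies the Gamma conjecture.} The rules commute with multiplication by a fixed variety, so $\cC$ is closed under products by Lemma \ref{lem-basic}(2). The bundle of full flags in a vector bundle is a tower of projective bundles over each bundle of partial flags. Hence a flag bundle lies in $\cC$ if and only if its base does.

\subsection{Wall-crossing with full flags}\label{sec-flags}

We recall the description of a simple wall in geometric invariant theory \cite[Section 4]{Tha96}. Let a reductive group $G$ act on a smooth variety $R$ with projective good quotient $R\git G$, and let $\mathcal H$ be a linearized line bundle. Suppose that each closed orbit has stabilizer $1$ or $\bC^*$. In the second case, suppose that $\bC^*$ acts nontrivially on $\mathcal H$ and with weights in $\{0,\pm1\}$ on the tangent space. The orbits of the second kind form a smooth closed subvariety $S\subset R\git G$, the \emph{centre} of the wall. Assume that the normal spaces $N_\pm$ of weights $\pm1$ descend, up to a twist, to vector bundles on $S$.

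Then the quotients $X_\pm$ defined by $\mathcal H^{\pm1}$ relative to $R\git G$ are smooth and projective. They are isomorphic away from $S$, and their parts over $S$ are $\bP(N_\pm)$. Their blow-ups along these parts coincide, where blowing up a whole component means deleting it. Consequently,
\begin{equation}\label{eq-flip}
\text{if }S\in\cC,\text{ then }\ X_+\in\cC\iff X_-\in\cC .
\end{equation}

We shall apply this to objects of a $\bC$-linear abelian category of finite length. The category comes with two exact functors $W_0,W$ to vector spaces, and $W_0\oplus W$ kills no nonzero object. We only consider objects with $\dim W_0\le1$, and call those with $\dim W_0=1$ \emph{framed}. In each application the objects with fixed numerical invariants form a stack $[R/G]$, with $R$ smooth and $R\git G$ projective. As usual, limits under one-parameter subgroups correspond to filtrations of objects, and we divide $G$ by the scalars.

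A \emph{flagged object} is an object $A$ with a full flag $W^1\subset\dots\subset W^n=W(A)$. Its index set $I$ consists of $1,\dots,n$, together with $0$ if $A$ is framed. A subobject $A'$ determines a subset $I(A')\subset I$. It consists of the $i\ge1$ at which $\dim(W(A')\cap W^i)$ jumps, together with $0$ if $A'$ is framed. A \emph{weight} is a vector $w\in\bQ^I$ with
\[
\sum_{i\in I}w_i=0,\qquad w_1>\dots>w_n .
\]
The flagged object is \emph{$w$-semistable} if $\sum_{i\in I(A')}w_i\le0$ for all subobjects $A'$. By the Hilbert--Mumford criterion, as in \cite{Kin94}, this is semistability on the flag bundle over $R$, relative to $R\git G$. So there is a projective moduli space $\cM(w)$.

Call $w$ \emph{generic} if no proper nonempty subset of $I$ has sum zero. Then $\cM(w)$ is smooth. It is also a fine moduli space, since the scalars act with weight one on the line $W^1$ or $W_0$.

\begin{lemma}\label{lem-walls}
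\begin{enumerate}
\item[(1)] The moduli spaces for two adjacent chambers of generic weights differ by a simple wall. If the wall is given by a partition $I=I'\sqcup I''$, its centre is a disjoint union of products $\cM(w')\times\cM(w'')$ of moduli spaces of flagged objects with index sets $I',I''$ and generic weights.
\item[(2)] For framed objects, take $w_0=\pm1$ and all other $w_i$ close to $\mp1/n$. Then stability does not depend on the flag. For $w_0=1$ it means that there is no proper framed subobject. For $w_0=-1$ it means that there is no nonzero unframed subobject.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) At a general point $w$ of the wall, $I'$ and $I''$ are the only proper nonempty subsets with sum zero. The index sets of the stable factors of a semistable flagged object partition $I$ and have sum zero. So a strictly polystable object is a sum $A'\oplus A''$ of two stable ones, with index sets $I'$ and $I''$. Its automorphism group modulo scalars is $\bC^*$. Deformation spaces are bilinear in the two summands, so the tangent weights are $0,\pm1$. A perturbation of $w$ across the wall has nonzero weight for this $\bC^*$. Finally, the universal families of the two factors make $N_\pm$ into vector bundles.

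(2) The sum over $I(A')$ is close to $\pm\big(\dim W_0(A')-\frac1n\dim W(A')\big)$. This number is nonzero unless $A'=0$ or $A'=A$.
\end{proof}

We call the two chambers in (2) the \emph{upper} and the \emph{lower} chamber. If $R\to J$ is a smooth invariant morphism and $T\to J$ is a morphism from a smooth projective variety, the same discussion applies to $R\times_JT$. The moduli spaces and the centres are then replaced by their fibre products with $T$.

\subsection{Symmetric products}

A curve $C$ is a \emph{Petri curve} if the multiplication map $H^0(L)\otimes H^0(K_C\otimes L^{-1})\to H^0(K_C)$ is injective for every line bundle $L$. The general curve of each genus has this property \cite{Gie82}.

\begin{prop}\label{prop-sym}
If $C$ is a Petri curve, then $\Sym^kC\in\cC$ for all $k\ge0$.
\end{prop}
\begin{proof}
For $k\le g-1$ use Lemma \ref{lem-basic}(4). For $k\ge2g-1$, $\Sym^kC$ is a projective bundle over $J=\Pic^kC$. So assume $g\le k\le2g-2$.

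Choose a map $\gamma:\cE_0\to\cE_1$ of vector bundles on $J$ that computes the cohomology of a Poincar\'e bundle. Their ranks $a,b$ satisfy $a-b=k-g+1>0$. The variety $\Sym^kC$ parametrizes a point $L\in J$ together with a line in $\ker\gamma_L$. The derivative $T_LJ\to\operatorname{Hom}(\ker\gamma_L,\operatorname{coker}\gamma_L)$ is dual to the Petri map \cite[Chapter IV]{ACGH85}, so it is surjective. Thus $\gamma$ defines a smooth morphism from $J$ to the stack of $b\times a$ matrices modulo $GL_a\times GL_b$. By base change, for each $n\ge0$ the space
\[
R_n=\big\{(L,\ \alpha:\cE_{0,L}\to\bC^n,\ \beta:\bC^n\to\cE_{1,L})\ :\ \beta\alpha=\gamma_L\big\}
\]
is smooth. By the first fundamental theorem of invariant theory, $R_n\git GL_n$ is the closed locus in $J$ where $\gamma$ has rank at most $n$.

We are in the setting of Section \ref{sec-flags}. An object consists of a sheaf $\mathcal F$ of finite length on $J$ and a factorization of $H^0(\mathcal F\otimes\cE_0)\to H^0(\mathcal F\otimes\cE_1)$ through a vector space $W$, and we set $W_0=H^0(\mathcal F)$. Framed objects are parametrized by the $R_n$, and unframed objects are vector spaces. Let $\cM_n(w)$ be the moduli space of framed flagged objects with $\dim W=n$. We show by induction on $n$ that $\cM_n(w)\in\cC$ for all generic $w$.

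In the lower chamber, and also for $n=0$, stability means that $\beta$ is injective. So $\cM_n(w)$ is a flag bundle over
\[
G_n=\{(L,W):\operatorname{im}\gamma_L\subset W\subset\cE_{1,L},\ \dim W=n\}.
\]
If not empty, this is the transverse zero locus of a section of $\operatorname{Hom}(\cE_0,\cE_1/W)$ in the Grassmann bundle of $\cE_1$. By adjunction its canonical class is $(a-b)\,c_1(\cE_1/W)$ plus a class from $J$. So $G_n$ is basic by Lemma \ref{lem-basic}(3).

At a wall, the unframed factor is a stable flagged vector space. It has dimension one, since otherwise the first line of the flag would destabilize it. So each centre is empty or of the form $\cM_{n-1}(w')$. The induction now follows from \eqref{eq-flip}.

In the upper chamber, stability means that $\alpha$ is surjective. For $n=a-1$, such an object is determined by the line $\ker\alpha\subset\ker\gamma_L$. So $\cM_{a-1}(w)$ is a flag bundle over $\Sym^kC$, and $\Sym^kC\in\cC$.
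\end{proof}

\section{Proof of the Gamma conjecture for moduli of bundles}\label{sec-proof}

Fix a smooth projective curve $C$ of genus $g\ge0$ with a finite, possibly empty, set of marked points. Fix also a rank $r$, a line bundle $\Lambda$ of degree $d$, and flag types and parabolic weights at the marked points. The weights are \emph{generic} if no numerical type of proper subbundle has the same parabolic slope as the whole bundle. Without marked points this means $\gcd(r,d)=1$. For generic weights, the stable parabolic bundles with determinant $\Lambda$ have a smooth projective fine moduli space $M$ \cite{MS80,BY99}.

\begin{thm}\label{thm-main}
For generic weights, $M$ satisfies the Gamma conjecture. In particular this holds for $M_C(r,\Lambda)$, whose domain of convergence contains $H^2$.
\end{thm}

We prove that $M\in\cC$ when $C$ is a Petri curve, and then deform the curve.

\subsection{Pairs with a flag}

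In this subsection $C$ is a Petri curve, and $q\in C$ is an unmarked point. For a vector bundle $F$ we put $W=F_q$. Section \ref{sec-flags} applies to the category of semistable bundles of a given slope. Let $\cB(r,d;w)$ be the resulting moduli space of flagged bundles. Tensoring with line bundles of degree zero shows that $\det:\cB(r,d;w)\to\Pic^dC$ is smooth.

A \emph{pair} is a vector bundle $F$ with a map $s:W_0\otimes\cO_C\to F$. For rational $\sigma>0$, its $\sigma$-slope is $(\deg F+\sigma\dim W_0)/\operatorname{rk}F$. The $\sigma$-semistable pairs of a given slope form an abelian category of finite length, with projective moduli spaces constructed as good quotients \cite{KN95}. For a framed $\sigma$-semistable pair we have $s\ne0$.

The obstruction space of such a pair is the cokernel of $H^1(\operatorname{End}F)\to H^1(F)$. It vanishes, because evaluation on $s$ is generically surjective. For $r\ge2$ this remains true for traceless endomorphisms. So the stack of framed $\sigma$-semistable pairs is smooth, and for $r\ge2$ it is smooth over $\Pic^dC$.

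We also allow $\sigma=0$, but only when $d>r(2g-2)$. In that case we take the category of all pairs with $F$ semistable of slope $d/r$ or zero, and we allow $s=0$. Since $H^1(F)=0$, the parameter space of framed objects is a vector bundle over that of semistable bundles. The group $GL(W_0)$ scales its fibres, so the good quotient is the projective moduli space of semistable bundles.

Section \ref{sec-flags} therefore applies for each $\sigma\ge0$. Let $\cP(r,d;\sigma,w)$ be the moduli space of framed flagged pairs.

\begin{prop}\label{prop-induction}
The following hold for all $r\ge1$, all $d$ and all generic $w$.
\begin{enumerate}
\item[(a)] If $T\in\cC$ and $T\to\Pic^dC$ is any morphism, then $T\times_{\Pic^dC}\cB(r,d;w)\in\cC$.
\item[(b)] $\cP(r,d;\sigma,w)\in\cC$ for every allowed $\sigma\ge0$.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on $r$. For $r=1$ we have $\cB=\Pic^dC$, and $\cP$ is either empty or $\Sym^dC$. So Proposition \ref{prop-sym} applies. Let $r\ge2$, fix $T$ as in (a), and write
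\[
\cP_T(\sigma,w)=T\times_{\Pic^dC}\cP(r,d;\sigma,w).
\]

\emph{Step 1: varying $w$.} Fix $\sigma$. If $\sigma=0$, restrict to the convex set of weights with $w_0>0$. At any wall both factors then have positive rank. Indeed, the framed object of rank zero occurs only for $\sigma=0$, and only at the wall $w_0=0$. By Lemma \ref{lem-walls}(1), the centre is a disjoint union of varieties
\[
\big(T\times\cP(r',d';\sigma,w')\big)\times_{\Pic^{d''}C}\cB(r'',d'';w''),\qquad r',r''<r .
\]
Here the first factor maps to $\Pic^{d''}C$ by the difference of the two determinants. It lies in $\cC$, by (b) for $r'$ and closure under products. So the centre lies in $\cC$ by (a) for $r''$. By \eqref{eq-flip}, whether $\cP_T(\sigma,w)$ lies in $\cC$ does not depend on $w$.

\emph{Step 2: varying $\sigma$.} Strictly semistable pairs exist only for a discrete set of values of $\sigma$, and $\cP_T(\sigma,w)$ is constant between consecutive ones. Let $\sigma_0$ be such a value and let $\eta>0$ be small. A framed pair is $(\sigma_0+\eta)$-stable exactly when it lies in the category at $\sigma_0$ and has no proper framed subobject there. This also holds for $\sigma_0=0$. For $\sigma_0>0$, it is $(\sigma_0-\eta)$-stable exactly when it lies in that category and has no nonzero unframed subobject there.

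By Lemma \ref{lem-walls}(2), the spaces for $\sigma_0\pm\eta$ are thus the spaces for the upper and lower chambers at $\sigma_0$. By Step 1, whether $\cP_T(\sigma,w)$ lies in $\cC$ does not depend on $\sigma$ either.

\emph{Step 3: the two ends.} For $\sigma>0$ the section generates a line subbundle of nonnegative degree, so semistability forces $\sigma\le(d+\sigma)/r$. Hence $\cP_T(\sigma,w)$ is empty for large $\sigma$, and all the spaces considered in Steps 1 and 2 lie in $\cC$. Taking $T=\Pic^dC$ proves (b), except when $\sigma=0$ and $w_0<0$. In that case the subobject $F$ is destabilizing and the space is empty.

To prove (a), twist by a line bundle so that $d$ is large. Take $\sigma=0$, a very small $w_0>0$, and $w_1,\dots,w_r$ close to the given weight. Stability now means that the flagged bundle is stable and $s\ne0$. So $\cP_T$ is the projective bundle with fibres $\bP H^0(F)$ over $T\times_{\Pic^dC}\cB(r,d;w)$, and this base lies in $\cC$.
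\end{proof}

If $\gcd(r,d)=1$, the fibre of $\cB(r,d;w)$ over $\Lambda$ is a flag bundle over $M_C(r,\Lambda)$. So we already have $M_C(r,\Lambda)\in\cC$ for Petri curves.

\subsection{Parabolic bundles}

\begin{prop}\label{prop-parabolic}
If $C$ is a Petri curve and the weights are generic, then $M\in\cC$.
\end{prop}
\begin{proof}
Add $q$ to the marked points, with a full flag. For generic parabolic weights $\mathbf a$, let $\mathcal N(\mathbf a)$ be the resulting moduli space with variable determinant. We claim that $T\times_{\Pic^dC}\mathcal N(\mathbf a)\in\cC$ for every $T\in\cC$ mapping to $\Pic^dC$. We use induction on $r$, the case $r=1$ being trivial.

Suppose that the weights at $q$ are small and all the others are much smaller. Then $\mathcal N(\mathbf a)$ is a fibre product of flag bundles over some $\cB(r,d;w)$, and Proposition \ref{prop-induction}(a) applies.

Any other chamber is reached by crossing walls at general points. The equation of a wall determines a partition of the indices of the flag at $q$ into two parts. So a strictly polystable parabolic bundle on the wall has exactly two summands, and they are not isomorphic. As in Lemma \ref{lem-walls}(1), the wall is simple; see also \cite{BH95}. Its centre is a disjoint union of varieties $(T\times\mathcal N')\times_{\Pic^{d''}C}\mathcal N''$, where $\mathcal N'$ and $\mathcal N''$ are moduli spaces of the same kind and of smaller rank. These lie in $\cC$ by induction, and \eqref{eq-flip} proves the claim.

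Finally take $T=\{\Lambda\}$, the given weights at the original points, and very small weights at $q$. We obtain a flag bundle over $M$.
\end{proof}

\subsection{Arbitrary curves}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Choose a deformation of $C$, the marked points and $\Lambda$ over a smooth algebraic curve, such that the general member is a Petri curve. The moduli spaces form a smooth projective family $M_s$. Restrict it to a small disc $D$ centred at the given member. Over $D$ the $K$-groups, the Chern classes and the Gromov--Witten invariants are constant. So convergence and the Stokes decompositions do not depend on $s$. By Proposition \ref{prop-parabolic}, $M$ is convergent and each Stokes decomposition comes from a decomposition of $K(M)$.

It remains to show that the projector $e_A$ of each summand $A$ is induced by a Fourier--Mukai functor on the central fibre. The class of a kernel is a difference of classes of two coherent sheaves. Sheaves on the fibres $M_s\times M_s$ are parametrized by countably many relative Quot schemes, each proper over $D$. The induced endomorphism of the $K$-group is locally constant on each of them. So the set of $s$ for which $e_A$ is induced by a kernel is a countable union of closed analytic subsets of $D$. This set is uncountable, hence equal to $D$.

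The last assertion holds because $M_C(r,\Lambda)$ is Fano.
\end{proof}

\begin{cor}\label{cor-genus0}
Let $C=\bP^1$. Then $(E\bullet_\bt)$ has simple eigenvalues $u_1,\dots,u_m$ for $\bt\in B^\circ_M$, so the quantum cohomology is semisimple there. For each admissible phase $\phi$, there is a basis $V_1,\dots,V_m$ of $K(M)$ with $\chi(V_a,V_a)=1$ and $\chi(V_b,V_a)=0$ for $b>a$, such that $e^{u_a/z}\cZ(V_a)$ tends to a normalized idempotent as $z\to0$ with $|\arg z-\phi|\le\frac\pi2$.
\end{cor}
\begin{proof}
In genus zero, the only basic variety used in Propositions \ref{prop-sym}, \ref{prop-induction} and \ref{prop-parabolic} is a point. In Step 3 of the proof of Theorem \ref{thm-criterion}, the spectrum for $Y$ is the disjoint union of the spectra for the $Z_j$. So simplicity of the generic spectrum passes in both directions along the rules defining $\cC$.

The same is true of the property that $\chi$ has determinant $1$ on every step of every growth filtration. Indeed, \eqref{eq-comparison} and the proof of Proposition \ref{prop-onepoint} only form semiorthogonal sums and orthogonal complements, and determinants are multiplicative in these.

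Hence $K(M)\cap\cV_a=\bZ V_a$ with $\chi(V_a,V_a)=1$. By \eqref{eq-steps}, $\cZ(V_a)$ is a multiple of the asymptotically exponential flat section attached to $u_a$ in \cite[Proposition 2.5.1]{GGI16}. By \eqref{eq-pairing}, the multiple is $\pm1$.
\end{proof}

\end{document}
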